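# Fourier Uniqueness in Higher Dimensions: Critical Density and Dithered Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a Schwartz function on $\mathbb R^d$ from discrete samples of the function and of its Fourier transform. The sharp sampling threshold is known on the line, but for $d\ge2$ it has been located only up to constant factors. We determine the critical density for stable recovery in every dimension: it is one sample per unit volume of phase space. To approach it, we break the aliasing cycles of a lattice by an arbitrarily small random dither. Powers of a dithered lattice with a long enough period almost surely allow stable recovery above the critical density, and fail even to give uniqueness below it. We also extend the Kulikov–Nazarov–Sodin uniqueness theorem to $\mathbb R^d$ with no loss in the constant.

## I. Introduction

Classical sampling theory recovers a signal from samples on the assumption that its spectrum is bounded. Radchenko and Viazovska [14] discovered that this assumption can be dropped if the spectrum is sampled too. An even Schwartz function on the line is determined by the values of $f$ and $\hat f$ at the points $\sqrt n$.

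Their proof uses modular forms, but the phenomenon turned out to be governed by density. Kulikov [7] bounded from below the number of nodes in such an interpolation formula. Kulikov, Nazarov and Sodin [8] then found the exact spacing at which uniqueness appears on the line.

Less is known in higher dimensions. Stoller [17] recovered functions from their restrictions to spheres. Ramos and Stoller [15] and Viazovska [18] constructed discrete uniqueness sets, while Radchenko and Stoller [13] constructed arithmetic sets on which uniqueness fails. Adve [1] identified the correct order of magnitude of the spacing. His necessary and sufficient conditions differ by constant factors, and we know of no earlier determination of the constant for any $d\ge2$.

One difficulty is that, in several variables, a regular pattern can waste most of its samples through aliasing. Park and Sahai [12] met the same difficulty in Kalman filtering with erased observations. They split the system into *eigenvalue cycles*, groups of modes whose ratios are roots of unity, and reduced each cycle to a rank condition. They then showed that randomly dithered sampling removes the rank deficiencies, because a nonzero analytic function almost never vanishes at a random point.

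We apply this idea to the sampling pattern seen from a point far from the origin. A separate argument shows that these local patterns decide the global problem with no loss in the constant.

Section II poses the problem and Section III fixes notation. Section IV explains the idea informally. Section V gives the critical density, and Section VI gives the phase transition for dithered sets. The proofs are in Section VII, with three analytic lemmas deferred to the Appendix.

## II. Problem Statement

Let $\mathcal S$ be the Schwartz space on $\mathbb R^d$, let $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$, and let $\|\cdot\|$ be the $L^2$ norm. For closed discrete sets $\Lambda,M\subset\mathbb R^d$, put
$$S_s(f)=\sup_{\lambda\in\Lambda}(1+|\lambda|)^s|f(\lambda)|+\sup_{\mu\in M}(1+|\mu|)^s|\hat f(\mu)|.$$

**Definition 1.** $(\Lambda,M)$ is a **uniqueness pair** if the only $f\in\mathcal S$ with $f|_\Lambda=0$ and $\hat f|_M=0$ is zero. It is **stable** if there are $s,C$ such that $\|f\|\le CS_s(f)$ for all $f\in\mathcal S$.

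Stability is a mild requirement, since any polynomial weight is allowed. It follows from any interpolation formula
$$f=\sum_\lambda f(\lambda)a_\lambda+\sum_\mu\hat f(\mu)b_\mu \tag{1}$$
in which the norms $\|a_\lambda\|,\|b_\mu\|$ and the number of nodes grow polynomially.

Fix $1<p,q<\infty$ with $1/p+1/q=1$. The symmetric case is $p=q=2$. Let $B_R$ be the closed ball of radius $R$ about the origin, and let $\omega_d$ be the volume of $B_1$.

**Definition 2.** Put
$$D_p(\Lambda)=\limsup_{R\to\infty}\frac{p\,\#(\Lambda\cap B_R)}{\omega_d^2R^{dp}}.$$
When $D_p(\Lambda)$ and $D_q(M)$ are finite, the **density** of the pair is $\mathcal D=D_p(\Lambda)^{1/p}D_q(M)^{1/q}$.

The dilation $(\Lambda,M)\mapsto(t\Lambda,t^{-1}M)$ preserves uniqueness, stability and $\mathcal D$. The problem is to find the infimum of $\mathcal D$ over stable pairs, which we call the *critical density*. The closest earlier results are the following.

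**Theorem 1 (Kulikov, Nazarov and Sodin [8]).** *Let $d=1$, and let $\Lambda=(\lambda_j)$ and $M=(\mu_j)$ be increasing sequences, unbounded in both directions. If*
$$\Big(\limsup_{|j|\to\infty}|\lambda_j|^{p-1}(\lambda_{j+1}-\lambda_j)\Big)^{1/p}\Big(\limsup_{|j|\to\infty}|\mu_j|^{q-1}(\mu_{j+1}-\mu_j)\Big)^{1/q}<\frac12,$$
*then $(\Lambda,M)$ is a uniqueness pair. If the same expression with lower limits exceeds $1/2$, it is not.*

**Theorem 2 (a case of the results of Adve [1]).** *Let $\Lambda=M=\{\delta|n|^{-1/2}n:n\in\mathbb Z^d\}$, with $n=0$ giving the origin. This is a uniqueness pair when $\delta$ is small enough, and it is not one when $\delta$ is large enough.*

The proof of Theorem 1 uses Wirtinger's inequality between consecutive nodes and counts zeros of entire functions of one variable. Both steps need replacements in $\mathbb R^d$. Our proofs do not use either theorem.

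## III. Definitions and Notations

A subscript on $\|\cdot\|$ restricts the domain of integration. The letters $C,\kappa$ denote positive constants that may change from line to line. We write $\check f$ for the inverse Fourier transform. The *spectrum* of a bounded function is the support of its distributional Fourier transform.

A scale parameter $c$ always determines a radius and a bandwidth by
$$R=c^{1/p},\qquad W=c^{1/q}.$$
Thus $W=R^{p-1}$, $R=W^{q-1}$ and $RW=c$.

Closed sets $\Gamma_j$ *converge* to a closed set $\Gamma$, possibly empty, if $\operatorname{dist}(w,\Gamma_j)\to\operatorname{dist}(w,\Gamma)$ for every $w$. Every sequence has a convergent subsequence. The next definition adapts Beurling's method of weak limits [2].

**Definition 3.** A **$p$-tangent** of $\Lambda$ is a limit of sets $|x_j|^{p-1}(\Lambda-x_j)$ with $|x_j|\to\infty$. We call $\Lambda$ **$p$-observable** if, for some $\sigma_0>1$, no nonzero bounded function with spectrum in $B_{\sigma_0}$ vanishes on a $p$-tangent of $\Lambda$.

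**Definition 4.** An **$N$-cycle** is a set of frequencies of the form $\xi+N^{-1}\mathbb Z^d$.

The function $e^{2\pi i\xi\cdot x}$ is an eigenfunction of each unit coordinate shift. Two frequencies lie in the same $N$-cycle exactly when the ratios of their eigenvalues are $N$th roots of unity. So these are the eigenvalue cycles of [12], for $d$ commuting shifts.

## IV. Fourier Uniqueness as an Extension of Band-Limited Sampling: Main Intuition

This section is only motivation.

### A. Counting

The phase-space region $B_R\times B_W$ carries about $\omega_d^2c^d$ degrees of freedom. If $D_p(\Lambda)=D_q(M)=\mathcal D$, then about $\mathcal D\omega_d^2c^d$ samples bear on this region. This suggests the threshold $\mathcal D=1$.

For a regularly distributed set, $\mathcal D=1$ means about $\omega_d|x|^{d(p-1)}$ points per unit volume near $x$. That is Landau's minimal rate [9] for the spectrum $B_{|x|^{p-1}}$. To approach the threshold, the local patterns should therefore waste almost nothing.

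### B. Breaking the Cycles

The set in Theorem 2 does waste samples when $d\ge2$. Its tangents along the first axis are translates of $\delta^2(\frac12\mathbb Z\times\mathbb Z^{d-1})$. A sine wave of frequency $1/(2\delta^2)$ in the second coordinate vanishes on such a set. Hence the set is not $2$-observable when $\delta^2\ge1/2$, that is, when $\mathcal D\le2^{d+1}/\omega_d$. This bound is $8/\pi$ in the plane and grows faster than exponentially with $d$.

A sampling pattern with period $N$ does not mix different $N$-cycles. On each cycle it acts by a finite matrix, with a row for each sample in a period and a column for each active frequency. For a lattice, columns can coincide. After dithering, every minor is nonzero, so only the numbers of rows and columns matter.

### C. Combining the Local Problems

Suppose all samples vanish. Local sampling bounds the energy of $f$ beyond radius $R$ by the energy of $\hat f$ beyond $\sigma W$, for some $\sigma>1$. That in turn is bounded by the energy of $f$ still farther out. As in [8], this forces very fast decay.

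We then multiply $f$ by a real exponential, which preserves its zeros. A convexity inequality lets us choose the exponential so that the product lives near radius $R$ and has bandwidth about $W$ at most. Local sampling rules out such a function.

## V. Critical Density Characterization

**Theorem 3.** *For every $d\ge1$ and $1<p<\infty$, the critical density is $1$:*

*(a) every stable pair with $D_p(\Lambda),D_q(M)<\infty$ has $\mathcal D\ge1$;*

*(b) every number greater than $1$ is the density of a stable pair.*

*Proof.* Part (a) is proved in Section VII-D. Part (b) follows from Theorem 5 below, with no samples erased. ∎

Part (a) is a dimension count of the kind used in [7, 9]. The main content is (b), which rests on the following passage from local to global.

**Theorem 4.** *If $\Lambda$ is $p$-observable and $M$ is $q$-observable, then $(\Lambda,M)$ is stable. Moreover, every continuous seminorm on $\mathcal S$ is at most $CS_s$ for some $C,s$.*

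*Proof.* This is Section VII-A. ∎

Applying the Hahn–Banach theorem to $f\mapsto f(x)$ then gives a pointwise formula (1) with polynomially bounded coefficients. Deleting finitely many points does not affect the hypothesis.

A first consequence extends the uniqueness half of Theorem 1. Put
$$\rho_p(\Lambda)=\limsup_{|x|\to\infty}|x|^{p-1}\operatorname{dist}(x,\Lambda).$$
On the line, this distance is largest at the midpoint of a gap, so the constant $1/2$ of Theorem 1 becomes $1/4$.

**Corollary 1.** *In any dimension, if $\rho_p(\Lambda)$ and $\rho_q(M)$ are finite and*
$$\rho_p(\Lambda)^{1/p}\rho_q(M)^{1/q}<\tfrac14,$$
*then $(\Lambda,M)$ is stable. For $p=q=2$, in every dimension, no larger constant guarantees even uniqueness.*

*Proof.* After a dilation, both quantities are at most some $\rho<1/4$. Every point of $\mathbb R^d$ then lies within distance $\rho$ of each tangent. Beurling's covering theorem [2] states that a bounded function with spectrum in $B_\sigma$ which vanishes on such a set is zero, provided $\sigma\rho<1/4$. So Theorem 4 applies.

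For sharpness, let $\tau=e^{i\phi}$ with $0<\phi<\pi/2$. The Fourier transform exchanges the Gaussian $\tau^{d/4}e^{-\pi\tau|x|^2}$ with its complex conjugate. Hence
$$f(x)=e^{-\pi|x|^2\cos\phi}\cos\big(\pi|x|^2\sin\phi-d\phi/4\big)$$
satisfies $\hat f=f$. It vanishes on spheres whose squared radii have spacing $1/\sin\phi$. A sufficiently fine discrete subset of these spheres has $\rho_2=1/(4\sin\phi)$. Let $\phi\to\pi/2$. ∎

## VI. Fourier Uniqueness with Dithered Sampling

Fix an amplitude $\Delta>0$, however small, and a period $N$. For $n\in\{0,\dots,N-1\}^d$, draw $t_n$ independently and uniformly from $[0,\Delta]^d$. We allow samples to be erased in any periodic pattern. If $J$ is the nonempty set of retained indices, put
$$Q=\bigcup_{n\in J}(n+t_n+N\mathbb Z^d),$$
$$\Lambda=\{\delta_1|y|^{1/p-1}y:y\in Q\},\qquad M=\{\delta_2|y|^{1/q-1}y:y\in Q\}.$$
Counting the points of $Q$ in large balls gives
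$$\mathcal D=\frac{|J|}{N^d}\cdot\frac{p^{1/p}q^{1/q}}{\omega_d(\delta_1\delta_2)^d}.$$

**Theorem 5.** *Given $d,p,\delta_1,\delta_2$ and $0<\epsilon<1$, there is $N_0$ with the following property. For each $N\ge N_0$, almost surely and simultaneously for all $J$:*

*(a) if $\mathcal D\ge1+\epsilon$, then $(\Lambda,M)$ is stable;*

*(b) if $\mathcal D\le1-\epsilon$, then the functions $f\in\mathcal S$ with $f|_\Lambda=0$ and $\hat f|_M=0$ form an infinite-dimensional space.*

*Proof.* Part (a) is proved in Section VII-B, and part (b) in Section VII-C. ∎

For example, dithering the lattice in Theorem 2 gives a transition which, as the period grows, converges to
$$\delta_\star=(2/\omega_d)^{1/(2d)}.$$
For $d=1$ this equals $1$, the value for the Radchenko–Viazovska nodes.

## VII. Proofs

### A. Proof of Theorem 4

We need three lemmas, which are proved in the Appendix. The first makes observability quantitative. Write
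$$u^*(x)=\sup\{|u(\lambda)|:\lambda\in\Lambda,\ |\lambda-x|\le1\},$$
where an empty supremum is zero.

**Lemma 1.** *If $\Lambda$ is $p$-observable, there are $\sigma>1$ and $C$ such that, for all large $R$, with $W=R^{p-1}$, every $u$ in the Sobolev space $H^d(\mathbb R^d)$ satisfies*
$$\|u\|_{|x|>R}\le\tfrac12\|u\|+C\|u^*\|_{|x|>R}+C\big\|(|\xi|/W)^d\hat u\big\|_{|\xi|>\sigma W}.$$

The second controls the tails $T(c)=\|f\|_{|x|^p>c}+\|\hat f\|_{|\xi|^q>c}$.

**Lemma 2.** *Under the hypotheses of Theorem 4, there is $\kappa>0$ such that for every $k$ there are $s,C$ with*
$$T(c)\le Cc^{-k}S_s(f)+Ce^{-\kappa c}\|f\|\qquad(f\in\mathcal S,\ c\ge1).$$

The third replaces the counting of zeros.

**Lemma 3.** *Let $f\ne0$, and suppose $e^{t|x|}f$ and $e^{t|\xi|}\hat f$ lie in $L^2$ for every $t$. Extend $f$ to an entire function and put*
$$\Phi(\eta,y)=\log\big\|e^{\eta\cdot x}f(x+iy/2\pi)\big\|,\qquad\eta,y\in\mathbb R^d.$$
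*Then for $0<\epsilon<1$,*
$$\Phi((1-\epsilon)\eta,\epsilon y)\le(1-\epsilon)\Phi(\eta,0)+\epsilon\Phi(0,y).$$

By Plancherel's theorem, $\Phi(0,y)=\log\|e^{-y\cdot\xi}\hat f\|$.

We first prove uniqueness. Suppose that $f\in\mathcal S$ is nonzero and all its samples vanish.

• *The decay rate.* Define
$$a=\sup\{t:e^{t|x|^p}f\in L^2\},\qquad b=\sup\{t:e^{t|\xi|^q}\hat f\in L^2\}.$$
Both are positive by Lemma 2, so Lemma 3 applies. Exchanging the roles of $f$ and $\hat f$ if necessary, assume $a\le b$.

The Beurling–Hörmander theorem in $\mathbb R^d$ [3] states that an $L^2$ function with
$$\iint|f(x)||\hat f(\xi)|e^{2\pi|x\cdot\xi|}\,dx\,d\xi<\infty$$
is zero. Since $|x\cdot\xi|\le|x|^p+|\xi|^q$, this excludes $a=b=\infty$. So $a<\infty$.

Young's inequality gives, for $t>0$,
$$tpW|x|\le|x|^p+(p-1)t^qc,\qquad qR|\xi|\le|\xi|^q+(q-1)c.$$
Apply these bounds with decay rates increasing to $a$. For fixed $t$, uniformly over unit vectors $\nu$, we obtain as $c\to\infty$
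$$\Phi(tpaW\nu,0)\le\big((p-1)t^q+o(1)\big)ac,\qquad\Phi(0,qaR\nu)\le\big(q-1+o(1)\big)ac.\tag{2}$$

• *Choice of the exponential.* There is a sequence $c\to\infty$, with vectors $\eta$ of length $paW$, along which
$$\Phi(\eta,0)=(p-1+o(1))ac.\tag{3}$$
Otherwise, for some $\gamma>0$, we would have $\Phi(paW\nu,0)\le(p-1-\gamma)ac$ for all large $c$ and all $\nu$. The norm of $f$ on the unit ball about $R\nu$ would then be at most
$$\exp\big(-(1+\gamma)aR^p+paR^{p-1}\big),$$
contradicting the definition of $a$.

Along this sequence, put $g=e^{\eta\cdot x-\Phi(\eta,0)}f$. Then $\|g\|=1$ and $g|_\Lambda=0$. Let $\sigma_1=\sigma^{1/p}>1$, with $\sigma$ from Lemma 1. Below, $\epsilon>0$ is small and fixed while $c\to\infty$.

• *Position of $g$.* By (2), (3) and $(p-1)q=p$,
$$\|e^{-\epsilon\eta\cdot x}g\|\le\exp\big((-p\epsilon+O(\epsilon^2)+o(1))ac\big).$$
On $|x|\le R/\sigma_1$, the weight on the left is at least $\exp(-p\epsilon ac/\sigma_1)$. For small $\epsilon$, it follows that
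$$\|g\|_{|x|\le R/\sigma_1}\to0.\tag{4}$$

• *Bandwidth of $g$.* By Lemma 3, the norms $\|g(\cdot+iy)\|$ are locally bounded in $y$. The Paley–Wiener theorem for tubes [16, Ch. III] therefore identifies the Fourier transform of $g(\cdot+iy/2\pi)$ as $e^{-y\cdot\xi}\hat g$. Thus
$$\log\|e^{-y\cdot\xi}\hat g\|=\Phi(\eta,y)-\Phi(\eta,0).$$
For any unit vector $\nu$, Lemma 3 and (2) give
$$\begin{aligned}\Phi(\eta,-\epsilon qaR\nu)&\le(1-\epsilon)\Phi\big(\tfrac{\eta}{1-\epsilon},0\big)+\epsilon\Phi(0,-qaR\nu)\\&\le\big((p-1)(1-\epsilon)^{1-q}+(q-1)\epsilon+o(1)\big)ac.\end{aligned}$$
Subtract (3), and use $(p-1)(q-1)=1$ and $R=c/W$. This gives
$$\big\|e^{\epsilon qac\,\nu\cdot\xi/W}\hat g\big\|\le\exp\big((q\epsilon+O(\epsilon^2)+o(1))ac\big).$$

Choose finitely many unit vectors such that $\max_\nu\nu\cdot\xi\ge|\xi|/\sqrt{\sigma_1}$ for all $\xi$. For large $c$ and all $t\ge\sigma_1$, we have $t^d\le\sigma_1^d\exp\big(\epsilon qac(t-\sigma_1)/\sqrt{\sigma_1}\big)$. Summing over the chosen vectors, we get for small $\epsilon$
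$$\big\|(|\xi|/W)^d\hat g\big\|_{|\xi|>\sigma_1W}\le C\exp\Big(\big(q\epsilon(1-\sqrt{\sigma_1})+O(\epsilon^2)+o(1)\big)ac\Big)\to0.\tag{5}$$

• *The contradiction.* Apply Lemma 1 to $g$ at radius $R/\sigma_1$. The frequency cutoff is $\sigma(R/\sigma_1)^{p-1}=\sigma_1W$. The left side tends to $1$ by (4). The right side tends to $1/2$ by (5), because $g^*=0$. So $(\Lambda,M)$ is a uniqueness pair.

• *Stability.* If stability fails, there are $f_j\in\mathcal S$ with $\|f_j\|=1$ and $S_j(f_j)\le1/j$. By Lemma 2, each of the norms
$$\|(1+|x|)^mf_j\|+\|(1+|\xi|)^m\hat f_j\|$$
is bounded in $j$. These norms generate the topology of $\mathcal S$, in which bounded sets are relatively compact. A subsequential limit has norm $1$ and zero samples, which is impossible.

Finally, substituting the stability inequality into Lemma 2 bounds each of these norms by some $CS_s$. ∎

### B. Sufficiency Proof of Theorem 5

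• *Breaking the cycles.* Call a finite set of points *generic* if
$$\det\big[e^{2\pi ik_l\cdot y_j/N}\big]_{j,l=1}^m\ne0$$
for every $m$, all distinct points $y_1,\dots,y_m$ of the set, and all distinct $k_1,\dots,k_m\in\mathbb Z^d$.

**Lemma 4.** *A generic set remains generic when almost any point is added. In particular, the points $n+t_n$ are almost surely generic.*

*Proof.* As in [12], we add one sample at a time and expand along its row. A determinant involving the new point $y$ is a trigonometric polynomial in $y$. Its frequencies are distinct, and its coefficients are cofactors, which are nonzero. Its zero set therefore has measure zero. There are only countably many determinants. ∎

The next lemma solves the periodic problem one cycle at a time. It is a form of multi-coset sampling; compare [4, 6, 11].

**Lemma 5.** *Let $Q=\bigcup_{j=1}^m(y_j+N\mathbb Z^d)$, where $y_1,\dots,y_m$ are generic.*

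*(i) Suppose a compact set $E$ meets each $N$-cycle in at most $m$ points. Then a bounded function with spectrum in $E$ which vanishes on $Q$ is zero.*

*(ii) Suppose an open set $E$ meets each $N$-cycle in at least $m$ points. Then for each $y\in Q$ there is $\ell$ with $\hat\ell\in C_c^\infty(E)$, $\ell(0)=1$, and $\ell(y'-y)=0$ for all $y'\in Q\setminus\{y\}$. It depends only on the coset of $y$.*

*Proof.* (i) Let $v$ be such a function. Its product with the Dirac comb on $y_j+N\mathbb Z^d$ is zero. Poisson summation gives the distributional identities
$$\sum_{k\in\mathbb Z^d}e^{2\pi ik\cdot y_j/N}\,\hat v(\xi+k/N)=0,\qquad1\le j\le m.$$
Near a given $\xi_0\in E$, at most $m$ terms are present. Their coefficient matrix has full column rank, so each of them vanishes near $\xi_0$. Hence $\hat v=0$.

(ii) By compactness, finitely many open balls $U_r$ cover $\mathbb R^d/N^{-1}\mathbb Z^d$, where each has a set $I_r\subset\mathbb Z^d$ of size $m$ with $U_r+I_r/N\subset E$. Choose $\psi_r\in C_c^\infty(U_r)$ with $\sum_{r,k}\psi_r(\xi+k/N)=1$.

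Genericity gives a trigonometric polynomial $h_r$, with frequencies in $I_r/N$, equal to $1$ on the coset of $y$ and to $0$ on the other cosets. Put
$$\ell(x)=N^d\sum_r\check\psi_r(x)h_r(x+y).$$
This works because $N^d\sum_r\check\psi_r(Nk)$ equals $1$ for $k=0$ and $0$ for all other $k\in\mathbb Z^d$. ∎

• *Normalization.* A dilation, independent of $J$, arranges that
$$\omega_d\delta_1^{dp}/p=\omega_d\delta_2^{dq}/q=:V.$$
Then $|J|=\mathcal DVN^d$. We describe the argument for $\Lambda$; the one for $M$ is identical.

We have $\Lambda=P^{-1}(Q)$, where $P(x)=\delta_1^{-p}|x|^{p-1}x$. With $\nu=x/|x|$,
$$DP(x)=|x|^{p-1}A_\nu,\qquad A_\nu=\delta_1^{-p}\big(I+(p-1)\nu\nu^T\big).$$
The ellipsoids $E_\nu=A_\nu^{-1}B_1$ are congruent and have volume $V$. For fixed $t>0$, each $N$-cycle meets $tE_\nu$, and also its interior, in
$$t^dVN^d+O(N^{d-1})\tag{6}$$
points. The error is uniform in $\nu$ and in the cycle.

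• *The tangents.* Let $\Gamma$ be a $p$-tangent along a sequence $x_j$. Passing to a subsequence, assume $x_j/|x_j|\to\nu$ and $P(x_j)\to y_0$ modulo $N\mathbb Z^d$. The maps
$$w\mapsto P(x_j+|x_j|^{1-p}w)-P(x_j)$$
converge to the invertible linear map $A_\nu$ in $C^1$ on compact sets. Hence $\Gamma\supset A_\nu^{-1}(Q-y_0)$.

Let $\sigma_0^d=1+\epsilon/2$. Suppose $v$ is bounded, has spectrum in $B_{\sigma_0}$, and vanishes on $\Gamma$. Then $y\mapsto v(A_\nu^{-1}(y-y_0))$ vanishes on $Q$ and has spectrum in $\sigma_0E_\nu$.

If $\mathcal D\ge1+\epsilon$ and $N$ is large, (6) shows that this ellipsoid meets each cycle in at most $|J|$ points. Lemmas 4 and 5(i) give $v=0$. Thus both sets are observable, and Theorem 4 applies. ∎

### C. Necessity Proof of Theorem 5

Keep the normalization above, and assume $\mathcal D\le1-\epsilon$. By Lemma 4, we may add one more generic coset to $Q$. Let $\Lambda',M'$ be the resulting enlarged sets, with all points in a large ball $B_{R_0}$ removed.

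We will show that every rapidly decreasing array of values on $(\Lambda',M')$, subject to finitely many linear conditions, is the array of samples of a Schwartz function. This suffices. Data supported on the added points then give an infinite-dimensional space of functions whose original samples vanish outside $B_{R_0}$. Vanishing at the original points inside $B_{R_0}$ costs only finitely many further conditions.

As in [1, 8], we interpolate on each side separately and then correct the errors.

• *Local interpolating functions.* Let $\theta^d=1-\epsilon/2$, and fix $\theta<\theta_1<1$. For large $N$, the interior of $\theta E_\nu$ meets each cycle in at least $|J|+1$ points, by (6).

For $\lambda\in\Lambda'$, let $\ell_\lambda$ be given by Lemma 5(ii) for this interior, with $y=P(\lambda)$ and $\nu=\lambda/|\lambda|$. A function that works for one direction also works for nearby directions. So the $\ell_\lambda$ can be drawn from a finite family.

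Fix a smooth $\chi$ supported in $B_1$ with $\chi(0)=1$, and put
$$\varphi_\lambda(x)=\chi(x-\lambda)\,\ell_\lambda\big(P(x)-P(\lambda)\big).$$
This function equals $1$ at $\lambda$ and $0$ at the other points of $\Lambda'$. Each of its Schwartz seminorms grows at most polynomially in $|\lambda|$. On its support, $|P(x)-P(\lambda)|\ge\kappa|\lambda|^{p-1}|x-\lambda|$, so
$$|\varphi_\lambda(x)|\le C\big(1+|\lambda|^{p-1}|x-\lambda|\big)^{-d-1}.\tag{7}$$
Also, for every $m$,
$$|\hat\varphi_\lambda(\xi)|\le C_m|\xi|^{-m}\qquad\text{when }|\xi|\ge\theta_1|\lambda|^{p-1}.\tag{8}$$

To prove (8), insert the Fourier integral of $\ell_\lambda$, with variable $\zeta\in\theta E_\nu$. The phase in $x$ has gradient $DP(x)\zeta-\xi$, and
$$|DP(x)\zeta|\le\big(\theta+O(1/|\lambda|)\big)|\lambda|^{p-1}.$$
For large $R_0$, the gradient therefore has length at least $\kappa|\xi|$. Each derivative of the phase is $O(|\xi|)$. Repeated integration by parts gives (8).

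Construct $\psi_\mu$ for $\mu\in M'$ in the same way. For rapidly decreasing $(\alpha,\beta)$, the function
$$f=\sum_\lambda\alpha_\lambda\varphi_\lambda+\sum_\mu\beta_\mu\check\psi_\mu\tag{9}$$
lies in $\mathcal S$. Its samples on $(\Lambda',M')$ are $(I+K)(\alpha,\beta)$, where the entries of $K$ are $\hat\varphi_\lambda(\mu)$ and $\check\psi_\mu(\lambda)$.

• *Splitting into shells.* Put $\tau=1/\theta_1$. Let $\Lambda_i$ consist of the points of $\Lambda'$ with $\tau^i\le|\lambda|^p<\tau^{i+1}$, and define $M_i$ using $|\mu|^q$. Let $\mathcal H_k$ be the sequence space with squared norm
$$\sum_i\tau^{2ki}\Big(\tau^{-id/q}\sum_{\Lambda_i}|\alpha_\lambda|^2+\tau^{-id/p}\sum_{M_i}|\beta_\mu|^2\Big).$$
The number of points grows polynomially, so $\bigcap_k\mathcal H_k$ is the space of rapidly decreasing arrays.

Write $K=K_1+K_2$, where $K_1$ contains the entries that send a shell $i$ to a shell $j<i$. Estimate (8), or its counterpart for $\psi_\mu$, applies to every entry of $K_2$. These entries decay faster than any power of $|\lambda|+|\mu|$. Hence $K_2$ is Hilbert–Schmidt between any two of the spaces $\mathcal H_k$.

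• *The inward part is small.* Let $\alpha$ be supported on $\Lambda_i$. Put $c=\tau^{i+1}$ and $u=\sum\alpha_\lambda\varphi_\lambda$. The enlarged periodic set is uniformly discrete, and $P$ is $CW$-Lipschitz on $B_R$. So the points of $\Lambda_i$ are $\kappa/W$-separated. By (7) and Cauchy–Schwarz,
$$\|u\|^2\le CW^{-d}\sum|\alpha_\lambda|^2.$$
Similarly, the points of $M'\cap B_W$ are $\kappa/R$-separated. Since $u$ is supported in $B_{R+1}$, the Plancherel–Pólya inequality gives
$$\sum_{\mu\in M'\cap B_W}|\hat u(\mu)|^2\le CR^d\|u\|^2\le C(R/W)^d\sum|\alpha_\lambda|^2.$$

The same reasoning applies with the two sides exchanged. Cons equently the block of $K_1$ from shell $i$ to shell $j$ has norm at most $C\tau^{-(k-d)(i-j)}$ on $\mathcal H_k$, with $C$ independent of $k$. Summing over $i-j\ge1$ shows that $\|K_1\|\le1/2$ on $\mathcal H_k$ for all $k\ge k_0$.

• *Successive cancellation.* The Neumann series for $(I+K_1)^{-1}$ cancels errors from the outer shells inward, and it converges on every $\mathcal H_k$ with $k\ge k_0$. Since $K_2$ is compact, the range of $I+K$ on $\mathcal H_{k_0}$ has finite codimension.

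If $z=(I+K)w$ is rapidly decreasing and $w\in\mathcal H_{k_0}$, then
$$w=(I+K_1)^{-1}(z-K_2w)$$
is rapidly decreasing too. So (9) supplies a Schwartz function with samples $z$. ∎

### D. Necessity Proof of Theorem 3

Suppose $\mathcal D<1$. After a dilation, both $D_p(\Lambda)$ and $D_q(M)$ are less than $1$. For some $\gamma>0$ and all large $c$,
$$\#(\Lambda\cap B_R)+\#(M\cap B_W)\le(1-\gamma)\omega_d^2c^d.$$

Let $\varphi$ be smooth, equal to $1$ on a unit cube, and supported inside the concentric open cube of side $1+\epsilon$. Consider the functions
$$\varphi\big(x-(1+\epsilon)k\big)e^{2\pi in\cdot x},$$
where $k,n\in\mathbb Z^d$ satisfy $(1+\epsilon)|k|\le(1-\epsilon)R$ and $|n|\le(1-\epsilon)W$. Their number is asymptotic to $(1-\epsilon)^{2d}(1+\epsilon)^{-d}\omega_d^2c^d$. For small $\epsilon$, this exceeds the number of samples above. So some combination $f$, whose coefficient vector has unit length, makes all those samples vanish.

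Disjointness of supports and Parseval's identity give $\|f\|\ge1$. For large $c$, the function $f$ is supported in $B_R$. If $|\xi|>W$, then $|\xi-n|\ge\epsilon|\xi|$ for every frequency used, so
$$|\hat f(\xi)|\le C_mc^{d/2}|\xi|^{-m}$$
for every $m$. Hence $S_s(f)\to0$ as $c\to\infty$, for each $s$. The pair is not stable. ∎

## VIII. Comments

Irregular sampling is a familiar remedy for aliasing. For band-limited signals it gives rates close to Landau's bound [4, 6, 10, 11], and random perturbations also remove lattice obstructions in phase retrieval [5]. Here the signals have no bandwidth restriction. Theorem 4 is what makes the cycle-breaking argument of [12] applicable, by reducing the problem to band-limited problems at infinity.

Several questions remain. We do not decide whether a stable pair with $\mathcal D$ exactly $1$ exists for $d\ge2$. The lower bound for arbitrary sets concerns stable pairs; failure of uniqueness itself below the threshold is proved here for the dithered sets. The dither repeats periodically, which keeps the local sampling constants uniform, and a dither drawn independently at every lattice point would need a further argument.

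Finally, for the undithered set of Theorem 2, the argument of Section VII-B with $N=1$ gives stability for $\delta<1/\sqrt2$ in every dimension. Indeed, $E_\nu\subset B_{\delta^2}$ then has diameter less than $1$. The exact threshold for that particular set is not determined here.

## IX. Appendix

### A. Proof of Lemma 1

Let $\sigma_0$ be as in Definition 3.

**Claim.** *For each $\epsilon>0$ there is $L$ such that, whenever $|x|\ge L$ and $v$ is bounded with spectrum in $B_{\sigma_0|x|^{p-1}}$,*
$$|v(x)|\le L\sup_{\lambda\in\Lambda,\ |\lambda-x|\le L|x|^{1-p}}|v(\lambda)|+\epsilon\|v\|_\infty.$$

Suppose this fails for $L=j$, at points $x_j$ and for functions $v_j$ with $\|v_j\|_\infty=1$. By Bernstein's inequality, the functions $w\mapsto v_j(x_j+|x_j|^{1-p}w)$ are uniformly Lipschitz. Along a subsequence they converge locally uniformly, and the rescaled sets converge to a tangent. The limit is bounded, has spectrum in $B_{\sigma_0}$, vanishes on the tangent, and has modulus at least $\epsilon$ at the origin. This contradicts observability and proves the claim.

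Next, put $\mathcal Mg(x)=\sup_y|g(y)|(1+W|y-x|)^{-d}$. Then
$$\|\mathcal Mg\|\le C_d\big\|(1+|\xi|/W)^d\hat g\big\|.\tag{10}$$
To see this, rescale to $W=1$ and use
$$\mathcal Mg(x)^2\le C\sum_{n\in\mathbb Z^d}(1+|n-x|)^{-2d}\sup_{n+[0,1]^d}|g|^2.$$
Integrate in $x$ and apply the Sobolev embedding on each cube.

Fix $1<\sigma<\sigma_0$. Fix $\psi\in\mathcal S$ with $\psi(0)=1$, $|\psi|\le1$, and spectrum in $B_{\sigma_0-\sigma}$. Write $u=v+h$, where $\hat v=\hat u\,\mathbf 1_{B_{\sigma W}}$.

Take $R$ so large that $R,W\ge L$. For $|x|>R$, apply the claim to $y\mapsto v(y)\psi(W(y-x))$, whose spectrum lies in $B_{\sigma_0W}$. The samples involved are within distance $L/W\le1$ of $x$, and $|v(\lambda)|\le|u(\lambda)|+|h(\lambda)|$. Therefore
$$|u(x)|\le|h(x)|+Lu^*(x)+L(1+L)^d\mathcal Mh(x)+\epsilon C_\psi\mathcal Mv(x).$$
By (10), $\|\mathcal Mv\|\le C_d(1+\sigma)^d\|u\|$. Choose $\epsilon$ so that $\epsilon C_\psi C_d(1+\sigma)^d\le1/2$. Taking norms over $|x|>R$ and applying (10) to $h$ proves the lemma. ∎

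### B. Proof of Lemma 2

Choose $\sigma>1$ so that Lemma 1 holds for both $(\Lambda,p)$ and $(M,q)$. Fix $\vartheta>0$ small enough that
$$\gamma=\frac{\sigma-\vartheta}{(1+3\vartheta)^{\max(p,q)}}>1.$$

• *A cutoff with small leakage.* Let $0\le\chi\le1$ be smooth, equal to $1$ on $B_{1+\vartheta}$, and supported in $B_{1+2\vartheta}$. Put
$$m=\chi(\cdot/R)*G,\qquad G(x)=(W/R)^{d/2}e^{-\pi(W/R)|x|^2}.$$
The Gaussian has mass $1$, of which at most $Ce^{-\kappa c}$ lies outside $B_{\vartheta R}$. Hence $0\le m\le1$, and
$$1-m\le Ce^{-\kappa c}\ \text{ on }B_R,\qquad m\le Ce^{-\kappa c}\ \text{ outside }B_{(1+3\vartheta)R}.\tag{11}$$
Let $w(\xi)=(1+|\xi|/W)^d$. Since $\hat m(\xi)=R^d\hat\chi(R\xi)e^{-\pi c|\xi/W|^2}$,
$$\int w|\hat m|\le C,\qquad\int_{|\xi|>\vartheta W}w|\hat m|\le Ce^{-\kappa c}.\tag{12}$$

• *One step outward.* Put $u=(1-m)f$, so that $\hat u=\hat f-\hat m*\hat f$. Split $\hat f$ at radius $(\sigma-\vartheta)W$. The weight $w$ is submultiplicative, so (12) and Young's convolution inequality give
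$$\|w\hat u\|_{|\xi|>\sigma W}\le C\|w\hat f\|_{|\xi|>(\sigma-\vartheta)W}+Ce^{-\kappa c}\|f\|.$$
Also $u^*(x)\le|x|^{-s}S_s(f)$.

By (11), $\|u\|\le\|u\|_{|x|>R}+Ce^{-\kappa c}\|f\|$. We can therefore absorb the term $\frac12\|u\|$ in Lemma 1. Using (11) once more, we obtain for large $c$ and $s>d/2$
$$\|f\|_{|x|>(1+3\vartheta)R}\le C\|w\hat f\|_{|\xi|>(\sigma-\vartheta)W}+C_sR^{d/2-s}S_s(f)+Ce^{-\kappa c}\|f\|.$$

A dyadic decomposition in $|\xi|^q$ bounds the first term on the right by $C\sum_{j\ge0}2^{jd}T(2^j(\sigma-\vartheta)c)$. Add the corresponding estimate for $\hat f$ and rescale $c$ by the factor $(1+3\vartheta)^{\max(p,q)}$. For each $k$ and a suitable $s$, this gives
$$T(c)\le C_0\sum_{j\ge0}2^{jd}T(2^j\gamma c)+C_kc^{-k}S_s(f)+Ce^{-\kappa c}\|f\|\qquad(c\ge c_0).\tag{13}$$
The constants $C_0$, $\kappa$ and $c_0\ge1$ do not depend on $k$.

• *Absorption.* Since $f\in\mathcal S$, the quantity $F(c)=\sup_{t\ge1}t^kT(tc)$ is finite. Apply (13) at $tc$, multiply by $t^k$, and take the supremum. For $k\ge d+1$,
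$$F(c)\le2C_0\gamma^{-k}F(c)+C_kc^{-k}S_s(f)+C_ke^{-\kappa c}\|f\|.$$
For large $k$, the first term can be absorbed into the left side. Since $T(c)\le F(c)$, the lemma follows for those $k$, and hence for all $k$. For $1\le c\le c_0$, use $T(c)\le2\|f\|$. ∎

### C. Proof of Lemma 3

Let $h$ be continuous and compactly supported, with $\|h\|=1$. On the strip $0\le\operatorname{Re}z\le1$, consider the analytic function
$$H(z)=e^{-i(1-z)^2\eta\cdot y/4\pi}\int e^{(1-z)\eta\cdot x}f(x+izy/2\pi)\,h(x)\,dx.$$
Fourier inversion shows that $f$ is bounded on sets with bounded imaginary part. Hence $|H(z)|\le Ce^{C|\operatorname{Im}z|}$, and the Phragmén–Lindelöf form of the three-lines theorem applies.

On $z=it$, the argument of $f$ is $x-ty/2\pi$. Cauchy–Schwarz and a translation bound the integral by $e^{t\eta\cdot y/2\pi}e^{\Phi(\eta,0)}$. The prefactor has modulus $e^{-t\eta\cdot y/2\pi}$, so $|H(it)|\le e^{\Phi(\eta,0)}$.

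On $z=1+it$, both exponential factors have modulus $1$, so $|H(1+it)|\le e^{\Phi(0,y)}$. Consequently
$$|H(\epsilon)|\le\exp\big((1-\epsilon)\Phi(\eta,0)+\epsilon\Phi(0,y)\big).$$
The prefactor has modulus $1$ at $z=\epsilon$. Taking the supremum over $h$ proves the lemma. ∎
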